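\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\rV}{\mathrm{V}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\lev}{\operatorname{lev}}

\begin{document}
\title{Dimension-free ball testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $s>0$, and any two measures $\sigma$ and $\omega$ without common point masses on $\mathbb{R}^{n}$ or on a separable Hilbert space,
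\[
\mathfrak{N}_{s}(\sigma,\omega)+\mathfrak{N}_{s}(\omega,\sigma)\approx\mathfrak{T}_{s}(\sigma,\omega)+\mathfrak{T}_{s}(\omega,\sigma),
\]
with constants that depend \emph{only on} $s$. Here $\mathfrak{N}_{s}(\sigma,\omega)$ is the $L^{2}(\sigma)\to L^{2}(\omega)$ norm of the vector Riesz transform with kernel $x/|x|^{s+1}$, and $\mathfrak{T}_{s}(\sigma,\omega)$ is its local testing characteristic over indicators of balls. Neither the measures nor their supports are assumed to be doubling.

We also show that for $s>1$ no such theorem follows from the size and smoothness of the kernel. For general smooth Calder\'on-Zygmund kernels on $\mathbb{R}^{n}$, the constant in a two-weight $T1$ theorem is at least of order $\sqrt{n}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: testing in high dimensions}

Let $T$ be a singular integral on $\mathbb{R}^{n}$ whose kernel has size $|x-y|^{-s}$, and let $\sigma$ and $\omega$ be two measures. A two-weight $T1$ theorem bounds the norm of $f\mapsto T(f\sigma)$ from $L^{2}(\sigma)$ to $L^{2}(\omega)$ by the action of $T$ and $T^{\ast}$ on indicators of cubes or balls. Lebesgue measure plays no part in this statement. If we test on balls, the dimension $n$ does not appear in it at all, and one can ask:
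\begin{equation}\label{question}
\text{Does the two-weight }T1\text{ theorem hold with a constant independent of }n\text{?}
\end{equation}

For the Hilbert transform, the $T1$ theorem was conjectured by Nazarov, Treil and Volberg and proved in \cite{LaSaShUr,Lac}, with common point masses treated in \cite{Hyt}. For Riesz transforms it was long known only under side conditions, such as the uniformly full dimension condition of Lacey and Wick \cite{LaWi}, who also exclude $s=n-1$. Alexis, Luna-Garcia and Sawyer \cite{AlLuSa} derived from this a Haar testing theorem for doubling measures, and identified the lack of stronger $T1$ theorems as the main limitation of their method. Very recently Li, Shen, Volberg and Wick \cite{LiShVoWi} proved the $T1$ theorem for the classical Riesz transform and arbitrary measures. They also discuss fractional orders, and an $L^{p}$ version appears in \cite{LiSaShWi}. Their proof uses spaces of polynomials in $n$ variables and an induction on the dimension of semialgebraic sets, and its constants depend on $n$.

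For general kernels this dependence cannot be removed. Theorem \ref{counter} below shows that the answer to (\ref{question}) is negative for smooth kernels of any order $s>1$. The reason is that an arbitrary function on the support of $\omega$ becomes \emph{linear} after a tiny perturbation of $\omega$ in an unused direction, and this can be exploited once for each direction. So we narrow the question.

\begin{description}
\item[Basic question for Riesz transforms] Fix $s>0$. Is the two-weight norm of the operator with kernel $(x-y)/|x-y|^{s+1}$ controlled by ball testing uniformly in $n$, and even in infinite dimensions?
\end{description}

Our main result, Theorem \ref{main} in Section \ref{sec:main}, answers this affirmatively for all $s>0$ and all measures without common point masses.

There are two obstacles. The first is that the space is not geometrically doubling, so the random cubes of \cite{NTV,HyMa} are not available. We use instead the random partitions of Calinescu, Karloff and Rabani \cite{CKR}, in the form developed in \cite{MeNa,NaTa}. In the spirit of Tolsa \cite{Tol}, we count generations by summing densities. The good and bad decomposition and the surgery argument of \cite{NTV} then reduce the problem to a model operator on a tree.

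The second obstacle is the one exhibited by the counterexample. Here we use that the derivative of the Riesz kernel is a multiple of the identity minus an operator of rank one. Hence the Riesz transform of a distant positive measure can be degenerate in fewer than $2s+2$ directions. This is a partial form of the reversal of energy in \cite{LaSaShUr,LaWi}. Testing then forces $\omega$ to lie near a smooth surface of bounded dimension, and on such a surface we prove a finite rank testing theorem. That theorem is reduced to polynomial testing as in \cite{LiShVoWi}, by weighted Alpert projections \cite{RaSaWi} and the matrix Carleson embedding theorem \cite{CuTr}. We obtain the polynomial tests from Schur's test and an induction on the rank, with no semialgebraic geometry.

\section{Preliminaries: Riesz transforms and weighted Haar projections}

Throughout, $X$ is a real separable Hilbert space of finite or infinite dimension, balls are closed, and measures are positive Borel measures that are finite on balls. The constants $c,C$, and those implicit in $\lesssim$ and $\approx$, depend only on $s$ unless a subscript indicates otherwise. We fix
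\[
D\equiv2s+2,\qquad\gamma\equiv\frac{1}{8D},\qquad\kappa\equiv\lceil s+1+2D\rceil,
\]
and note that $\gamma(s+2)\leq\frac18$.

\subsection{The operators: Riesz transforms of order $s$}

For $\varepsilon>0$ put
\[
\Gamma(z)\equiv(|z|^{2}+\varepsilon^{2})^{-\frac{s+1}{2}},\qquad K(z)\equiv z\,\Gamma(z),\qquad T_{\sigma}f(x)\equiv\int K(x-y)f(y)\,d\sigma(y).
\]
Derivatives are measured in the operator norm, so that $|\nabla^{m}K(z)|\lesssim_{m}(|z|+\varepsilon)^{-s-m}$. Let $\mathfrak{N}_{s}(\sigma,\omega)$ be the supremum over $\varepsilon$ of the norm of $T_{\sigma}:L^{2}(\sigma)\to L^{2}(\omega;X)$, computed on functions of bounded support. With $B$ ranging over balls and $r_{B}$ denoting the radius, the testing and Muckenhoupt characteristics are
\[
\mathfrak{T}_{s}(\sigma,\omega)\equiv\sup_{\varepsilon,B}\frac{\Vert\mathbf{1}_{B}T_{\sigma}\mathbf{1}_{B}\Vert_{L^{2}(\omega;X)}}{\sqrt{\sigma(B)}},\qquad A_{2}^{s}(\sigma,\omega)\equiv\sup_{B}\frac{\sqrt{\sigma(B)\omega(B)}}{r_{B}^{s}}.
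\]

In $\mathbb{R}^{n}$, working coordinatewise compares $\mathfrak{N}_{s}(\sigma,\omega)$ with $\mathfrak{N}_{s}(\omega,\sigma)$ only up to a factor $\sqrt n$. We therefore treat both at once. Let $x\in X$ act on $Y\equiv\mathbb{R}\oplus X$ by $x\cdot(a,b)\equiv(\langle x,b\rangle,ax)$. This is a symmetric operator of norm $|x|$. Then $T_{\sigma}$ acts on $Y$-valued functions, its adjoint is $-T_{\omega}$, and its norm dominates both scalar norms. We write $T=T_{\sigma}$, and $\Vert\cdot\Vert$ always denotes the relevant Hilbert space norm.

\subsection{Grids and the model operator}\label{sec:model}

Let $Z$ be the support of $\sigma+\omega$. A \emph{grid} $\cD$ on a Borel set $Q_{0}\subset Z$ is a sequence of countable Borel partitions $\cD_{k}$, $k\leq k_{0}$, of $Q_{0}$ such that $\cD_{k_{0}}=\{Q_{0}\}$, $\cD_{k-1}$ refines $\cD_{k}$, and each \emph{cell} $Q\in\cD_{k}$ has diameter at most $\ell(Q)\equiv2^{k}$. Cells of different generations are regarded as different, and $Q\subsetneq Q'$ means that $Q$ is a strict descendant of $Q'$. We fix a point $x_{Q}$ in each cell, and put
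\[
\rho_{Q}(x)\equiv\min\{\ell(Q),\operatorname{dist}(x,Z\setminus Q)\}.
\]
Let $f_{Q}$ be the $\sigma$-average of $f$ on $Q$, where a null cell inherits the value of its parent. Let $\Delta_{Q}$ be the $\sigma$-weighted Haar projection, so that $\Delta_{Q}f=f_{Q'}-f_{Q}$ on each child $Q'$ of $Q$. Let $\mathcal{M}$ be the associated maximal operator. We use Doob's inequality and the scalar Carleson embedding theorem freely.

Let $\cD'$ be a second grid on $Q_{0}$, with $\omega$-weighted Haar projections $\Delta_{J}'$. A finite set $\cJ\subset\cD'$ is a \emph{good family} if each $J\in\cJ$ is assigned a cell $I_{J}\in\cD$ containing $J$, with $\ell(I_{J})\geq32\ell(J)$ and
\begin{equation}\label{good}
\rho_{Q}(x_{J})\geq2^{-\gamma k}\ell(Q)\qquad\text{whenever }Q\supseteq I_{J}\text{ and }\ell(Q)=2^{k}\ell(J).
\end{equation}
We call $k=k(J,Q)$ the depth of $J$ in $Q$. Let $\cJ(Q)\equiv\{J\in\cJ:I_{J}\subseteq Q\}$, and let $\cJ_{k}(Q)$ consist of those of depth $k$. For $Q\supsetneq I_{J}$, let $Q_{J}$ be the child of $Q$ containing $I_{J}$.

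Let $\cH_{J}\equiv\Delta_{J}'L^{2}(\omega)$ and $\cH\equiv\bigoplus_{J\in\cJ}\cH_{J}$. For $g$ in $\cH$, $\cH\otimes X$ or $\cH\otimes Y$, we write $g(J)$ for its components, $|g(J)|$ for their norms, and $\Vert g\Vert_{\cI}$ for the norm of its restriction to $\cI\subset\cJ$. The \emph{model operator} $\Pi:L^{2}(\sigma;Y)\to\cH\otimes Y$ is given by
\begin{equation}\label{model}
\Pi f(J)\equiv\Delta_{J}'T\Big(f_{I_{J}}\mathbf{1}_{I_{J}}+\sum_{Q\supsetneq I_{J}}f_{Q}\mathbf{1}_{Q\setminus Q_{J}}\Big).
\end{equation}
Its testing vectors $\Phi_{Q}\in\cH\otimes X$ are given by $\Phi_{Q}(J)\equiv\Delta_{J}'T\mathbf{1}_{Q}$ for $J\in\cJ(Q)$, and $\Phi_{Q}(J)\equiv0$ otherwise.

Finally, let $\fm_{J}\equiv\ell(J)^{2}\omega(J)$, and let $|\psi|_{J}$ be the Lipschitz constant of $\psi$ on $B_{J}\equiv B(x_{J},\ell(J))$. Then
\begin{equation}\label{basic}
|\Delta_{J}'\psi|\leq\fm_{J}^{1/2}|\psi|_{J},\qquad\sum_{J\in\cJ_{k}(Q)}\fm_{J}\Big(\frac{\sigma(Q)}{\ell(Q)^{s+1}}\Big)^{2}\leq4^{-k}a(Q)^{2}\sigma(Q),
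\end{equation}
where $a(Q)\equiv\ell(Q)^{-s}\sqrt{\sigma(Q)\omega(Q)}\leq A_{2}^{s}(\sigma,\omega)$.

\section{Main results: ball testing}\label{sec:main}

\begin{theorem}\label{main}
For each $s>0$ there is a constant $C_{s}$ with the following property. If $X$ is a real separable Hilbert space, and $\sigma,\omega$ are measures on $X$ with no common point masses, then
\[
\mathfrak{N}_{s}(\sigma,\omega)+\mathfrak{N}_{s}(\omega,\sigma)\leq C_{s}\big(\mathfrak{T}_{s}(\sigma,\omega)+\mathfrak{T}_{s}(\omega,\sigma)\big).
\]
\end{theorem}

The reverse inequality holds trivially with constant $1$. The next result, proved in Section \ref{sec:counter}, shows that the special form of the kernel matters.

\begin{theorem}\label{counter}
Let $s>1$ and $n\geq2$. There are measures $\sigma,\omega$ on $\mathbb{R}^{n}$ with disjoint finite supports, and an operator $U$ with a smooth real kernel satisfying $|\nabla_{x,y}^{m}U(x,y)|\lesssim_{m}|x-y|^{-s-m}$ for all $m\geq0$, such that $A_{2}^{s}(\sigma,\omega)\lesssim1$ and
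\[
\Vert U(\mathbf{1}_{E}\sigma)\Vert_{L^{2}(\omega)}^{2}\lesssim\sigma(E),\qquad\Vert U^{\ast}(\mathbf{1}_{E}\omega)\Vert_{L^{2}(\sigma)}^{2}\lesssim\omega(E)\qquad\text{for all sets }E,
\]
while $f\mapsto U(f\sigma)$ has norm at least $\sqrt{n-1}$ from $L^{2}(\sigma)$ to $L^{2}(\omega)$.
\end{theorem}

By Lemma \ref{A2} below, after multiplying $\sigma$ by a constant we may assume in Theorem \ref{main} that
\begin{equation}\label{H}
\mathfrak{T}_{s}(\sigma,\omega)+\mathfrak{T}_{s}(\omega,\sigma)+A_{2}^{s}(\sigma,\omega)\leq1.
\end{equation}
We fix $\varepsilon>0$. Theorem \ref{main} is then a consequence of the next two results.

\begin{theorem}\label{thm:model}
If (\ref{H}) holds, then every model operator satisfies $\Vert\Pi\Vert\lesssim1$.
\end{theorem}

\begin{theorem}\label{thm:reduction}
Suppose that (\ref{H}) holds, and that all model operators for $(\sigma,\omega)$ and for $(\omega,\sigma)$ have norm $\lesssim1$. Then $T:L^{2}(\sigma;Y)\to L^{2}(\omega;Y)$ has norm $\lesssim1$.
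\end{theorem}

We prove Theorem \ref{thm:reduction} in this section and Theorem \ref{thm:model} in Section \ref{sec:tree}. We begin with two consequences of testing. The symmetrization in the first is taken from \cite[Lemma 2.1]{LiShVoWi}.

\begin{lemma}\label{A2}
If $\sigma$ and $\omega$ have no common point masses, then $A_{2}^{s}(\sigma,\omega)\lesssim\mathfrak{T}\equiv\mathfrak{T}_{s}(\sigma,\omega)+\mathfrak{T}_{s}(\omega,\sigma)$.
\end{lemma}

\begin{proof}
Let $B$ have radius $r$ and $\sigma(B)>0$. Let $z$ be the barycenter of $\mathbf{1}_{B}\sigma$, and put
\[
E\equiv\iint_{B\times B}|x-y|^{2}d\omega(x)d\sigma(y)=\sigma(B)\int_{B}|x-z|^{2}d\omega+\omega(B)\int_{B}|y-z|^{2}d\sigma.
\]
With $\varepsilon=r$, the oddness of $K$ gives
\[
\frac{E}{(3r)^{s+1}}\leq\iint_{B\times B}\langle x-y,K(x-y)\rangle=\int_{B}\langle x-z,T_{\sigma}\mathbf{1}_{B}\rangle d\omega+\int_{B}\langle y-z,T_{\omega}\mathbf{1}_{B}\rangle d\sigma\leq\mathfrak{T}\sqrt{E}.
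\]
So $E\lesssim\mathfrak{T}^{2}r^{2s+2}$. By Chebyshev's inequality, $\sigma(B)\omega(B)\leq\sigma(B')\omega(B')+C\mathfrak{T}^{2}r^{2s}$ with $B'=B(z,r/2)$. Now iterate. The balls shrink to a point, which is not a common point mass, so the product of their measures tends to zero.
\end{proof}

From now until Section \ref{sec:counter} we assume (\ref{H}). Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{lemma}\label{vitali}
Let $S$ be a cell. For $x\in S$ with $\rho_{S}(x)>0$, write $T\mathbf{1}_{S}(x)=u_{S}(x)+v_{S}(x)$, where
\[
u_{S}(x)\equiv\int K(x-y)\,\chi\Big(\frac{50|x-y|}{\rho_{S}(x)}\Big)d\sigma(y).
\]
Then $\int|u_{S}|^{2}d\omega\lesssim\sigma(S)$, and $|v_{S}(x)-v_{S}(x')|\lesssim|x-x'|\,\sigma(S)\rho_{S}(x)^{-s-1}$ if $|x-x'|\leq\rho_{S}(x)/2$. In particular,
\begin{equation}\label{test}
\Vert\Phi_{S}\Vert^{2}\lesssim\sigma(S).
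\end{equation}
\end{lemma}

\begin{proof}
The bound for $v_{S}$ follows from the kernel estimates, since $\rho_{S}$ is $1$-Lipschitz. For $t\in2^{\mathbb{Z}}$ let $S_{t}\equiv S\cap\{t\leq\rho_{S}<2t\}$ and $S_{t}'\equiv S\cap\{t/2\leq\rho_{S}\leq3t\}$. It suffices to show $\int_{S_{t}}|u_{S}|^{2}d\omega\lesssim\sigma(S_{t}')$. Put $\theta(x)\equiv t^{-s}\sigma(B(x,t/2))$. By Fubini's theorem,
\[
\int_{S_{t}}\theta^{2}d\omega\leq t^{-2s}\int_{S_{t}'}\sigma(B(y,t))\,\omega(B(y,t))\,d\sigma(y)\leq\sigma(S_{t}').
\]
For $x\in S_{t}$, let $r(x)$ be the largest $r=10^{-i}t$, $i\geq2$, with $\sigma(B(x,10r))\leq10^{s+1}\sigma(B(x,r))$. Put $r(x)=0$ if there is none. Summing a geometric series gives $\int_{r(x)<|x-y|\leq t/2}|K(x-y)|d\sigma(y)\lesssim\theta(x)$. This handles the points with $r(x)=0$.

For the other points, select a maximal disjoint family $\{B_{i}\}$ among the balls $B(x,r(x))$, in order of decreasing radius. Each $B(x,r(x))$ lies in some $3B_{i}$, and then $|u_{S}(x)-T\mathbf{1}_{3B_{i}}(x)|\lesssim\theta(x)$. By ball testing,
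\[
\sum_{i}\int_{3B_{i}}|T\mathbf{1}_{3B_{i}}|^{2}d\omega\leq\sum_{i}\sigma(3B_{i})\lesssim\sum_{i}\sigma(B_{i})\leq\sigma(S_{t}').
\]
For (\ref{test}), use Bessel's inequality on $u_{S}$, and (\ref{good}) and (\ref{basic}) on $v_{S}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
\emph{Step 1: densities.} Let $\varphi:[0,\infty)\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[0,8]$ and to $0$ on $[9,\infty)$. Put
\[
a(x,k)\equiv2^{-ks}\Big(\int\varphi(2^{-k}|x-y|)d\sigma(y)\int\varphi(2^{-k}|x-y|)d\omega(y)\Big)^{1/2}\leq9^{s}.
\]
For any functions $w_{k}\geq0$ we have
\begin{equation}\label{schur}
\sum_{k}\iint_{|x-y|\leq2^{k+2}}\frac{\min\{w_{k}(x),w_{k}(y)\}}{2^{ks}}|f(y)||g(x)|\,d\sigma(y)d\omega(x)\leq\Vert f\Vert\Vert g\Vert\sup_{x}\sum_{k}w_{k}(x)a(x,k).
\end{equation}
To see this, apply Cauchy--Schwarz, attaching the factor $\big(\omega(B(y,2^{k+2}))/\sigma(B(x,2^{k+2}))\big)^{1/2}$ to $|g(x)|^{2}$ and its reciprocal to $|f(y)|^{2}$.

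Write $K=\sum_{k}K_{k}$ with $K_{k}(z)\equiv K(z)\big(\chi(2^{-k}|z|)-\chi(2^{1-k}|z|)\big)$. Let $N_{k}$ be the norm of $T$ when both measures are restricted to $B(0,2^{k})$. Since $\varepsilon$ is fixed, (\ref{schur}) gives $N_{k}=O(k)$ as $k\to\infty$. By iteration it therefore suffices to prove, for every $k_{0}$, that
\begin{equation}\label{absorb}
N_{k_{0}-3}\leq C+\tfrac12N_{k_{0}-1}.
\end{equation}
So let $f,g$ have norm at most $1$ and be supported in $B(0,2^{k_{0}-3})$. By testing on this ball we may assume that both have mean zero. Let $Q_{0}\equiv Z\cap B(0,2^{k_{0}-1})$.

For $k\leq k_{0}$ put $L(x,k)\equiv\sum_{m=k}^{k_{0}}a(x,m)$. If $|x-y|\leq2^{k+2}$ and $m\geq k$, then $|a(x,m)^{2}-a(y,m)^{2}|\lesssim2^{k-m}$. Hence
\begin{equation}\label{lip}
|L(x,k)-L(y,k)|\lesssim1\ \text{ if }|x-y|\leq2^{k+2},\qquad0\leq L(x,k-1)-L(x,k)\lesssim1.
\end{equation}
The \emph{level} of a cell $Q$ of generation $k$ is $\lev Q\equiv\lfloor\inf_{x\in Q}L(x,k)\rfloor$. It does not decrease when we pass to descendants.

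\emph{Step 2: random grids.} Let $\mu\equiv\sigma+\omega$. For each $k<k_{0}$, choose a radius $R$ uniformly in $[2^{k-5},2^{k-4}]$, and independent points $z_{1},z_{2},\dots$ from the normalized restriction of $\mu$ to $B(0,2^{k_{0}})$. Partition $Q_{0}$ by assigning each point to the first $z_{i}$ within distance $R$. Let $\cD_{k}$ be the common refinement of these partitions for $k,\dots,k_{0}-1$.

Let $x\in Z\cap B(0,2^{k_{0}-2})$ and $t\leq2^{k-6}$. The $k$th partition does not cut $B(x,t)$ if the first $z_{i}$ in $B(x,R+t)$ lies in $B(x,R-t)$. Using $1-u\leq\log(1/u)$ and integrating in $R$, we see that the probability of a cut is
\[
\lesssim\frac{t}{2^{k}}\log\frac{\mu(B(x,2^{k}))}{\mu(B(x,2^{k-6}))}.
\]
Suppose now that $L(x,j)-L(x,k)\geq10\cdot9^{s}+1$. Then $a(x,i)\geq1/(k-j)$ for some $j\leq i\leq k-10$. For $m\geq k$, the ratio $\mu(B(x,2^{m}))/\mu(B(x,2^{m-6}))$ is at most the product of the same ratios for $\sigma$ and $\omega$. By (\ref{H}), this product is at most $4^{(m-j)s}(m-j)^{2}$. Summing over $m\geq k$, we find that the cell $Q\in\cD_{k}$ containing $x$ satisfies
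\begin{equation}\label{prob}
\mathbb{P}\big(\rho_{Q}(x)<t\big)\lesssim t\,2^{-k}(k-j),\qquad t>0.
\end{equation}

Let $\cD'$ be an independent copy of $\cD$, and let $r$ be a large integer depending only on $s$. Call $J\in\cD_{j}'$ \emph{good} if $\rho_{Q}(x_{J})\geq2^{-\gamma(k-j)}\ell(Q)$ whenever $x_{J}\in Q\in\cD_{k}$ and $L(x_{J},k)\leq L(x_{J},j)-r/2$. By (\ref{lip}), the last inequality forces $k-j\geq cr$. The top cell is good, and all other cells with $\Delta_{J}'g\neq0$ lie in $B(0,2^{k_{0}-2})$. By (\ref{prob}), given $\cD'$, each of them is bad with probability $\lesssim2^{-cr}$. Define good cells of $\cD$ symmetrically.

By martingale convergence we may stop the Haar expansions of $f$ and $g$ at a fixed generation. Splitting them into good and bad parts, we have $\mathbb{E}\Vert f_{\mathrm{bad}}\Vert+\mathbb{E}\Vert g_{\mathrm{bad}}\Vert\lesssim2^{-cr}$. Put $\sL_{i}\equiv\sum_{\lev Q=i}\Delta_{Q}$, and define $\sL_{i}'$ likewise. It remains to estimate the finite sum $\sum_{i,i'}\langle T\sL_{i}f_{\mathrm{good}},\sL_{i'}'g_{\mathrm{good}}\rangle$.

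\emph{Step 3: separated levels.} Write $h=f_{\mathrm{good}}$. The terms with $i<i'-r$ add up to
\[
\sum_{J\text{ good}}\langle\Delta_{J}'Th^{J},\Delta_{J}'g\rangle,\qquad h^{J}\equiv\sum_{\lev I<\lev J-r}\Delta_{I}h.
\]
Let $I_{J}$ be the largest cell of $\cD$ that contains $x_{J}$ and has level at least $\lev J-r$. If $I_{J}=Q_{0}$ then $h^{J}=0$. For large $r$, (\ref{lip}) shows that any finite set of the remaining good $J$ is a good family. Moreover
\[
\Delta_{J}'Th^{J}-\Pi h(J)=\sum_{Q\supsetneq I_{J}}\ \sum_{I\subseteq Q,\ \lev I<\lev J-r}\Delta_{J}'T(\mathbf{1}_{Q\setminus Q_{J}}\Delta_{I}h).
\]
In each nonzero term, either $I=Q$, or $I$ is disjoint from $Q_{J}$ and we can use that $\Delta_{I}h$ has mean zero. If $\ell(I)=2^{-m}\ell(Q)$ and $J\in\cJ_{k}(Q)$, then in both cases (\ref{good}) gives
\[
|T(\mathbf{1}_{Q\setminus Q_{J}}\Delta_{I}h)|_{J}\lesssim2^{-m}2^{k/8}\ell(Q)^{-s-1}\sigma(I)^{1/2}\Vert\Delta_{I}h\Vert.
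\]
By Cauchy--Schwarz in $I$ and (\ref{basic}), the terms with given $m$ and $k$ have norm $\lesssim2^{-m-k/2}$ in $\cH\otimes Y$. Since $\Vert\Pi\Vert\lesssim1$, the sum over $i<i'-r$ is $O(1)$. The sum over $i'<i-r$ is symmetric.

\emph{Step 4: nearby levels.} In the terms with $|i-i'|\leq r$, replace $g_{\mathrm{good}}$ by $g$. This costs at most $(2r+1)N_{k_{0}-1}\Vert g_{\mathrm{bad}}\Vert$. Fix $i$. Let $j(x)$ be the largest $j$ with $L(x,j)\geq i+r$, or $-\infty$ if there is none. Let $\Omega_{i}$ be the set of $x$ such that either $j(x)=-\infty$, or $x$ lies in a maximal cell $Q\in\cD$ of level greater than $i$ with $\rho_{Q}(x)\geq2^{j(x)}$.

Apply (\ref{prob}) with $t=2^{j(x)}$ and with $k$ chosen so that $i+C\leq L(x,k)\leq i+2C$. This gives $\mathbb{P}(x\notin\Omega_{i})\lesssim2^{-cr}$ on the support of $\sL_{i'}'g$. Since $\Omega_{i}$ is independent of $\cD'$, replacing each $\sL_{i'}'g$ by $\mathbf{1}_{\Omega_{i}}\sL_{i'}'g$ has expected total cost $\lesssim r2^{-cr}N_{k_{0}-1}$. We claim that $b\equiv\sL_{i}h$ satisfies
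\begin{equation}\label{diag}
\Vert\mathbf{1}_{\Omega_{i}}Tb\Vert\lesssim r\Vert b\Vert.
\end{equation}
Granting this and taking $r$ large, we obtain (\ref{absorb}).

To prove (\ref{diag}), note that $b$ is constant on each maximal cell $Q$ of level greater than $i$. When $j(x)$ is finite, subtract $u_{Q}(x)\cdot b_{Q}$ from $Tb(x)$. By Lemma \ref{vitali}, the subtracted function has norm $\lesssim\Vert b\Vert$. What remains involves only those $K_{k}$ with $k\leq k_{0}$ and $L(x,k)\leq i+r+C$, and those with $L(x,k)\leq i$ are unaffected by the subtraction.

Next, $b$ is supported on the maximal cells $S$ of level $i$, and has mean zero on each. If $L(x,k)\leq i-C$ and $S$ meets $B(x,2^{k+1})$, then $\ell(S)\leq2^{k-c(i-L(x,k))}$ by (\ref{lip}). So the remainder is dominated by
\[
\sum_{k\leq k_{0}}\frac{w_{k}(x)}{2^{ks}}\int_{B(x,2^{k+2})}|b|\,d\sigma,\qquad w_{k}(x)\equiv2^{-c(i-L(x,k))_{+}}\mathbf{1}_{\{L(x,k)\leq i+r+C\}}.
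\]
By the definition of $L$ we have $\sum_{k}w_{k}(x)a(x,k)\lesssim r$. Now (\ref{diag}) follows from (\ref{lip}) and (\ref{schur}), after enlarging $C$.
\end{proof}

\section{The model operator}\label{sec:tree}

In this section we prove Theorem \ref{thm:model}. The grids and the good family are fixed, $\sigma(Q_{0})>0$, and all functions in $L^{2}(\sigma)$ are supported in $Q_{0}$. For $u\geq0$ we introduce the Poisson integral
\begin{equation}\label{poisson}
\rP_{J}u\equiv\int_{Q_{0}\setminus I_{J}}\Gamma(x_{J}-y)u(y)\,d\sigma(y)\lesssim\sum_{Q\supsetneq I_{J}}\frac{2^{k(J,Q)/8}}{\ell(Q)^{s+1}}\int_{Q\setminus Q_{J}}u\,d\sigma.
\end{equation}
If $h$ vanishes on $I_{J}$, then $Th$ has Lipschitz constant $\lesssim\rP_{J}|h|$ on $6B_{J}$. In particular $|\Delta_{J}'Th|\lesssim\fm_{J}^{1/2}\rP_{J}|h|$.

\subsection{A coarser tree}

Call a cell $Q$ \emph{regular} if $\sigma(Q)/\ell(Q)^{D}\geq\sigma(Q')/\ell(Q')^{D}$ for all $Q'\supseteq Q$. (A related selection is made in \cite{LiShVoWi}.) Call $Q\subsetneq S$ \emph{deep} in $S$ if $\rho_{S}\geq C_{0}\ell(S)^{1-2\gamma}\ell(Q)^{2\gamma}$ on $Q$. Here $C_{0}$ is a large constant depending only on $s$.

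We define a tree of \emph{nodes}. The root is $Q_{0}$, and the \emph{successors} of a node $S$ are the maximal cells that are both regular and deep in $S$. We write $\widehat{Q}$ for the predecessor of a node $Q$. For large $C_{0}$,
\begin{equation}\label{harnack}
\Gamma(x-y)\leq2\Gamma(x'-y)\qquad\text{for }x,x'\in Q\text{ and }y\in Z\setminus\widehat{Q}.
\end{equation}
Put $\rV_{Q}(H)\equiv\inf_{z\in X}\int_{Q}|H-z|^{2}d\omega$, which is superadditive in $Q$. If $\widehat{Q}=S$, then Lemma \ref{vitali} and deepness give $\rV_{Q}(v_{S})\lesssim\omega(Q)\sigma(S)^{2}\ell(S)^{-2s}$. Hence
\begin{equation}\label{osc}
\sum_{Q}\rV_{Q}(T\mathbf{1}_{S})\lesssim\sigma(S)\qquad\text{for any disjoint nodes }Q\subsetneq S.
\end{equation}

Let $\cZ(S)$ be the set of cells $Q\subseteq S$ contained in no successor of $S$, and let $D_{S}\equiv\sum_{Q\in\cZ(S)}\Delta_{Q}$. On each successor $Q$ of $S$, the function $D_{S}f$ equals $\delta_{Q}f\equiv f_{Q}-f_{\widehat{Q}}$. So $\sum_{Q}|\delta_{Q}f|^{2}\sigma(Q)\leq\Vert f\Vert^{2}$. For a node $R$ put
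\begin{equation}\label{PiR}
\Pi_{R}f\equiv\Phi_{R}\cdot f_{R}+\sum_{\text{nodes }Q\subsetneq R}\Phi_{Q}\cdot\delta_{Q}f.
\end{equation}

\begin{lemma}\label{zone}
For $Q\in\cZ(S)$ define $j(Q)$ by $\ell(S)=2^{j(Q)}\ell(Q)$. For any numbers $c_{Q}\geq0$,
\begin{equation}\label{zonebound}
\sum_{J}\fm_{J}\Big(\sum_{Q\supseteq I_{J}}2^{k(J,Q)/8}\frac{c_{Q}\,\sigma(Q)}{\ell(Q)^{s+1}}\Big)^{2}\lesssim\sup_{j}\sum_{j(Q)=j}c_{Q}^{2}\,\sigma(Q).
\end{equation}
Moreover $\Vert\Pi-\Pi_{Q_{0}}\Vert\lesssim1$.
\end{lemma}

\begin{proof}
Let $Q\in\cZ(S)$, $j=j(Q)$ and $J\in\cJ_{k}(Q)$. Let $Q^{\ast}$ be the smallest regular cell containing $Q$. Then $Q^{\ast}\in\cZ(S)$, and we put $j^{\ast}=j(Q^{\ast})$. We have $\sigma(Q)\leq2^{-D(j-j^{\ast})}\sigma(Q^{\ast})$, and so $a(Q)^{2}\leq4^{-(j-j^{\ast})}$.

Either $Q^{\ast}=S$, or $Q^{\ast}$ is not deep in $S$. In both cases $\rho_{S}(x_{J})\lesssim2^{-2\gamma j^{\ast}}\ell(S)$, so (\ref{good}) gives $k+j\geq2j^{\ast}-C$. Thus $2^{-k}a(Q)^{2}\lesssim2^{-j}$. Now (\ref{zonebound}) follows from (\ref{basic}) and Minkowski's inequality in $j$ and $k$.

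By summation by parts, $\Pi_{Q_{0}}f$ is given by (\ref{model}) with $f_{Q}$ replaced by $f_{S}$ for $Q\in\cZ(S)$. The resulting change in the sum over $Q\supsetneq I_{J}$ is controlled by (\ref{zonebound}) with $c_{Q}=|f_{Q}-f_{S}|=|(D_{S}f)_{Q}|$.

The remaining change is $\Phi_{I_{J}}(J)\cdot(D_{S}f)_{I_{J}}$, where $I_{J}\in\cZ(S)$. For $Q\in\cZ(S)$, use (\ref{zonebound}) with coefficient $1$ on the cells of $\cZ(S)$ inside $Q$, and $0$ elsewhere, to compare $\Phi_{I_{J}}(J)$ with $\Phi_{Q}(J)$. With (\ref{test}) this gives
\[
\sum_{J:\ I_{J}\subseteq Q,\ I_{J}\in\cZ(S)}|\Phi_{I_{J}}(J)|^{2}\lesssim\sigma(Q).
\]
Apply the Carleson embedding theorem to each $D_{S}f$ and sum in $S$.
\end{proof}

\subsection{Poisson estimates}

The map $u\mapsto(\rP_{J}u)_{J}$ need not be bounded from $L^{2}(\sigma)$ to $\ell^{2}(\fm)$ with a uniform constant. The next lemma gives substitutes.

\begin{lemma}\label{weak}
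Let $0\leq u\in L^{2}(\sigma)$.
\begin{enumerate}
\item[(a)] Suppose that $\tau_{J}>0$, and that $\tau_{J'}\lesssim2^{\kappa k}\tau_{J}$ whenever $J\in\cJ_{k}(Q)$ and $J'\in\cJ(Q)$ for some cell $Q$. If $0\leq\nu_{J}\leq\tau_{J}^{2}\fm_{J}$, then $\sum_{J}\nu_{J}\tau_{J}^{-1}\rP_{J}u\lesssim\Vert u\Vert(\sum_{J}\nu_{J})^{1/2}$.
\item[(b)] For $t>0$ we have $t^{2}\sum\{\fm_{J}:\rP_{J}u\geq t\}\lesssim\Vert u\Vert^{2}$.
\item[(c)] If $u$ is supported in a node $R$, and $v\geq0$ vanishes on $R$, then
\[
\sum\{\fm_{J}(\rP_{J}v)^{2}:J\in\cJ(R),\ \rP_{J}u\geq\rP_{J}v\}\lesssim\Vert u\Vert^{2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $k$. Let $w_{Q}$ and $\nu_{Q}$ be the sums of $\nu_{J}/\tau_{J}$ and of $\nu_{J}$ over $\cJ_{k}(Q)$, and put $h_{Q}\equiv\ell(Q)^{-s-1}w_{Q}\mathbf{1}_{Q}$. By (\ref{poisson}) it suffices to show that $\Vert\sum_{Q}h_{Q}\Vert^{2}\lesssim(k+1)4^{-k}\sum_{J}\nu_{J}$.

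Let $E_{j}$ be the sum of $\langle h_{Q},h_{Q'}\rangle$ over pairs of cells $Q'\subseteq Q$ with $\ell(Q')=2^{-j}\ell(Q)$. Since $\nu_{J}/\tau_{J}\leq\sqrt{\nu_{J}\fm_{J}}$, (\ref{basic}) gives $\Vert h_{Q}\Vert^{2}\leq4^{-k}\nu_{Q}$. Hence $E_{j}\leq4^{-k}\sum\nu_{J}$. Also, with $\tau^{\ast}\equiv\max_{J\in\cJ(Q)}\tau_{J}$,
\[
\sum_{Q'}\frac{w_{Q'}\sigma(Q')}{\ell(Q')^{s+1}}\leq\tau^{\ast}4^{-k}\sum_{Q'}\ell(Q')\sqrt{\sigma(Q')\omega(Q')}\leq\tau^{\ast}4^{-k}2^{-j}\ell(Q)^{s+1}.
\]
As $\tau^{\ast}w_{Q}\lesssim2^{\kappa k}\nu_{Q}$, we obtain $E_{j}\lesssim4^{-k}\min\{1,2^{\kappa k-j}\}\sum\nu_{J}$. Now sum in $j$.

(b) In (a) take $\tau_{J}=1$, and $\nu_{J}=\fm_{J}$ on the set in question and $0$ elsewhere.

(c) Split $\rP_{J}u$ into the contribution of the successor $Q$ of $R$ containing $I_{J}$, if there is one, and the rest. The rest has $\ell^{2}(\fm)$ norm $\lesssim\Vert u\Vert$, by (\ref{zonebound}) with the averages of $u$ over the cells of $\cZ(R)$ as coefficients. So we need only consider those $J$ with $\rP_{J}(u\mathbf{1}_{Q})\geq\frac12\rP_{J}v$. By (\ref{harnack}), $\rP_{J}v$ is constant on $\cJ(Q)$ up to a factor $2$. Apply (b) to each $u\mathbf{1}_{Q}$.
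\end{proof}

From here on $F,G,I,Q,R,S$ denote nodes unless we say otherwise. The cells $I_{J}$ keep their meaning. Let $\cI\subset\cJ(R)$ and $\cI(Q)\equiv\cI\cap\cJ(Q)$. A \emph{system} on $\cI$ is a family of vectors $\Psi_{Q}\in\cH\otimes X$, $Q\subseteq R$, with $\Psi_{Q}$ supported in $\cI(Q)$. Its \emph{increments} are $\Psi_{\widehat{Q}}(J)-\Psi_{Q}(J)$ for $J\in\cI(Q)$. Its operator $\Pi^{\Psi}$ is defined by (\ref{PiR}) with $\Psi$ in place of $\Phi$. The next lemma lets us change the increments after discarding a small part of a given vector.

\begin{lemma}\label{discard}
Let $\Psi$ be a system on $\cI$, and let
\[
\widetilde{\Psi}_{Q}(J)\equiv\Psi_{Q}(J)-\sum_{I_{J}\subseteq Q'\subsetneq Q}E_{J,Q'},\qquad\text{where }|E_{J,Q}|\leq e_{J}\rP_{J}\mathbf{1}_{\widehat{Q}\setminus Q}.
\]
Suppose that $0\leq g\in\ell^{2}(\cI)$ satisfies $\sum_{J}g_{J}e_{J}\rP_{J}u\leq B\Vert u\Vert\Vert g\Vert$ for all $u\geq0$. Then for each $\eta>0$ there is $\cI_{1}\subset\cI$ such that, for all $Q$ and $f$,
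\[
\Vert g\Vert_{\cI\setminus\cI_{1}}\leq\eta\Vert g\Vert,\qquad\Vert\widetilde{\Psi}_{Q}-\Psi_{Q}\Vert_{\cI_{1}}\leq\frac{B}{\eta}\sigma(Q)^{1/2},\qquad\Vert\Pi^{\widetilde{\Psi}}f-\Pi^{\Psi}f\Vert_{\cI_{1}}\leq\frac{2B}{\eta}\Vert f\Vert.
\]
\end{lemma}

\begin{proof}
Let $\mathcal{E}u\equiv(e_{J}\rP_{J}u)_{J}$ and $b\equiv\mathcal{E}^{\ast}g$, so that $\Vert b\Vert\leq B\Vert g\Vert$. Let $\cI_{1}$ consist of those $J$ with $g_{J}>0$ and $(\mathcal{E}b)_{J}\leq(B/\eta)^{2}g_{J}$. Then
\[
\Vert g\Vert_{\cI\setminus\cI_{1}}^{2}\leq(\eta/B)^{2}\langle\mathcal{E}b,g\rangle=(\eta/B)^{2}\Vert b\Vert^{2}\leq\eta^{2}\Vert g\Vert^{2}.
\]
By Schur's test with the pair $b,g$, the positive operator $\mathcal{E}:L^{2}(\sigma)\to\ell^{2}(\cI_{1})$ has norm at most $B/\eta$. Finally, $|\widetilde{\Psi}_{Q}(J)-\Psi_{Q}(J)|\leq(\mathcal{E}\mathbf{1}_{Q})_{J}$, and the difference of the two operators at $J$ is $\sum_{I_{J}\subseteq Q\subsetneq R}E_{J,Q}\cdot f_{\widehat{Q}}$, which is bounded by $(\mathcal{E}\mathcal{M}f)_{J}$.
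\end{proof}

\subsection{The finite rank argument}

We use the matrix Carleson embedding theorem of Culiuc and Treil \cite{CuTr}, for the filtration on the finite set $\cI$ generated by the sets $\cI(S)$. Let $W_{J}$ and $A_{S}$ be positive semidefinite $N\times N$ matrices, and let $W(S)\equiv\sum_{J\in\cI(S)}W_{J}$. If $\sum_{S\subseteq S_{0}}A_{S}\leq W(S_{0})$ for all $S_{0}$, then for all $\xi_{J}\in\mathbb{R}^{N}$,
\begin{equation}\label{CT}
\sum_{S}\Big|A_{S}^{1/2}W(S)^{-1}\sum_{J\in\cI(S)}W_{J}\xi_{J}\Big|^{2}\lesssim_{N}\sum_{J}\langle W_{J}\xi_{J},\xi_{J}\rangle.
\end{equation}
The inverse is taken on the range of $W(S)$. The singular case follows from the invertible one: replace $W_{J}$ by $W_{J}+t$ and $\xi_{J}$ by $(W_{J}+t)^{-1}W_{J}\xi_{J}$, and let $t\downarrow0$.

Fix a node $R$, a set $\cJ_{\ast}\subset\cJ(R)$, and a space $\cP$ of real polynomials on $X$ of degree at most $\kappa$, which contains the constants and has dimension $N$. Fix $X$-valued functions $\psi_{Q}$, $Q\subsetneq R$, and put $\psi_{Q}^{\ast}\equiv\sum_{Q\subseteq Q'\subsetneq R}\psi_{Q'}$. Let $\mathfrak{C}^{m}(Q)$ be the set of nodes $m$ steps below $Q$. We assume that
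\begin{gather}
|\psi_{Q}|_{J}\lesssim\rP_{J}\mathbf{1}_{\widehat{Q}\setminus Q}\qquad\text{for }J\in\cJ_{\ast}(Q),\label{F1}\\
\sum_{I\in\mathfrak{C}^{m}(Q)}\ \inf_{p\in\cP\otimes X}\ \sum_{J\in\cJ_{\ast}(I)}\fm_{J}|\psi_{Q}^{\ast}-p|_{J}^{2}\lesssim4^{-m}\sigma(Q)\qquad\text{for }m\geq0.\label{F2}
\end{gather}

\begin{proposition}\label{rank}
Let $\Psi$ be a system on $\cI\subset\cJ_{\ast}$ with $\Vert\Psi_{Q}\Vert\leq B\sigma(Q)^{1/2}$ for all $Q$, and with increments $\sa_{J}\psi_{Q}$. Here $\sa_{J}$ is a linear map from real Lipschitz functions on $B_{J}$ to $\cH_{J}$, applied coordinatewise, such that $|\sa_{J}\psi|\leq B\fm_{J}^{1/2}|\psi|_{J}$ for $X$-valued $\psi$. Then $\Vert\Pi^{\Psi}\Vert\lesssim_{B,N}1$.
\end{proposition}

\begin{proof}
Let $\mathcal{N}\subset\cP$ be the common kernel of the $\sa_{J}$, $J\in\cI$. We use induction on the codimension of $\mathcal{N}$, for all $B$ simultaneously. Write $\sa_{S}\psi\equiv(\sa_{J}\psi)_{J\in\cI(S)}$ and $\mathcal{V}_{S}\equiv\sa_{S}\cP\subset\cH$. With $\mathbf{e}=(1,0)\in Y$, let $\mathfrak{P}$ be the least constant such that
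\[
\Vert(\Pi^{\Psi})^{\ast}(v\otimes\mathbf{e})\Vert\leq\mathfrak{P}\Vert v\Vert\qquad\text{for all }S\text{ and all }v\in\mathcal{V}_{S}.
\]

\emph{Step 1: $\Vert\Pi^{\Psi}\Vert\lesssim_{N}B+\mathfrak{P}$.} We may assume $f_{R}=0$. Let $\sE_{S}$ be the orthogonal projection onto $\mathcal{V}_{S}$, and $\sE_{S}^{\perp}$ the projection onto its complement in $\bigoplus_{J\in\cI(S)}\cH_{J}$. The Alpert projections $\sW_{S}\equiv\sE_{S}^{\perp}-\sum_{\widehat{Q}=S}\sE_{Q}^{\perp}$ are mutually orthogonal, and $\sE_{Q}^{\perp}=\sum_{I\subseteq Q}\sW_{I}$. Since $\sW_{I}$ annihilates $\mathcal{V}_{I}$, (\ref{F2}) gives
\[
\sum_{I\in\mathfrak{C}^{m}(Q)}\Vert\sW_{I}\sa_{Q}\psi_{Q}^{\ast}\Vert^{2}\lesssim B^{2}4^{-m}\sigma(Q).
\]
On $\cI(Q)$ we have $\Psi_{Q}=\Psi_{R}-\sa_{Q}\psi_{Q}^{\ast}$. Hence $\sum_{I\subseteq Q}\Vert\sW_{I}\Psi_{R}\Vert^{2}\lesssim B^{2}\sigma(Q)$, and
\[
\sum_{Q}\sE_{Q}^{\perp}\Psi_{Q}\cdot\delta_{Q}f=\sum_{I}\sW_{I}\Psi_{R}\cdot f_{I}-\sum_{m\geq0}\sum_{Q}\sum_{I\in\mathfrak{C}^{m}(Q)}\sW_{I}\sa_{Q}\psi_{Q}^{\ast}\cdot\delta_{Q}f.
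\]
This has norm $\lesssim B\Vert f\Vert$, by Carleson embedding for the first sum and orthogonality for each $m$.

It remains to bound $\sum_{Q}\langle\Psi_{Q}\cdot\delta_{Q}f,\sE_{Q}g\rangle$ for $g\in\cH\otimes Y$. On $\cI(Q)$ we have $\sE_{Q}g=\sW_{\widehat{Q}}g+\sE_{\widehat{Q}}g$. The terms $\sW_{\widehat{Q}}g$ contribute at most $B\Vert f\Vert\Vert g\Vert$. The others contribute $\sum_{S}\langle D_{S}f,D_{S}(\Pi^{\Psi})^{\ast}\sE_{S}g\rangle$. For $v\in\cH$ and $y\in Y$,
\[
D_{S}(\Pi^{\Psi})^{\ast}(v\otimes y)=\beta_{S}(v)\cdot y,\qquad\beta_{S}(v)\equiv D_{S}\Big(\sum_{\widehat{Q}=S}\langle\Psi_{Q},v\rangle\frac{\mathbf{1}_{Q}}{\sigma(Q)}\Big)\in L^{2}(\sigma;X).
\]
Choose an orthonormal basis $\{v_{i}\}$ of $\mathcal{V}_{S}$ that diagonalizes the form $\Vert\beta_{S}(v)\Vert^{2}$, and write $\sE_{S}g=\sum_{i}v_{i}\otimes y_{i}$. If $g^{\alpha}\in\cH$ are the coordinates of $g$ in an orthonormal basis of $Y$, then
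\[
\Vert D_{S}(\Pi^{\Psi})^{\ast}\sE_{S}g\Vert^{2}\leq N\sum_{i}\Vert\beta_{S}(v_{i})\Vert^{2}|y_{i}|^{2}=N\sum_{\alpha}\Vert\beta_{S}(\sE_{S}g^{\alpha})\Vert^{2}.
\]
The quadratic forms $W_{J}(p)\equiv|\sa_{J}p|^{2}$ and $A_{S}(p)\equiv\Vert\beta_{S}(\sa_{S}p)\Vert^{2}$ on $\cP$ satisfy $\sum_{S\subseteq S_{0}}A_{S}\leq\mathfrak{P}^{2}W(S_{0})$. Apply (\ref{CT}), choosing $\xi_{J}$ so that $\sa_{J}\xi_{J}$ is the projection of $g^{\alpha}(J)$ onto $\sa_{J}\cP$. We get $\sum_{S}\Vert\beta_{S}(\sE_{S}g^{\alpha})\Vert^{2}\lesssim_{N}\mathfrak{P}^{2}\Vert g^{\alpha}\Vert^{2}$. This completes Step 1. It also settles the case $\mathcal{N}=\cP$, where $\mathfrak{P}=0$.

\emph{Step 2: polynomial testing.} Let $v=\sa_{S}p\neq0$. Put $g_{J}\equiv|v(J)|$ and $\tau_{J}\equiv\min_{z\in\mathcal{N}}|p-z|_{J}$. Since $\mathcal{N}$ contains the constants and $p\notin\mathcal{N}$, we have $\tau_{J}>0$. Also $g_{J}\leq B\tau_{J}\fm_{J}^{1/2}$. Restriction to lines shows that the Lipschitz constant of a polynomial of degree at most $\kappa$ on $2^{k+1}B_{J}$ is $\lesssim2^{\kappa k}$ times its Lipschitz constant on $B_{J}$. So Lemma \ref{weak}(a) applies to the numbers $B\tau_{J}$, and gives
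\[
\sum_{J}g_{J}^{2}\tau_{J}^{-1}\rP_{J}u\lesssim B\Vert u\Vert\Vert g\Vert.
\]
By the Hahn--Banach theorem there are linear functionals $c_{J}$ that vanish on $\mathcal{N}$, with $c_{J}p=1$ and $|c_{J}\psi|\leq|\psi|_{J}/\tau_{J}$. By duality the last bound persists for $X$-valued $\psi$. The maps $\widetilde{\sa}_{J}\psi\equiv\sa_{J}\psi-\sa_{J}p\otimes c_{J}\psi$ satisfy our hypothesis with constant $2B$, and they annihilate both $\mathcal{N}$ and $p$.

Apply Lemma \ref{discard} on the set $\cI(S)$ with $E_{J,Q}=\sa_{J}p\otimes c_{J}\psi_{Q}$. By (\ref{F1}) we may take $e_{J}=Cg_{J}/\tau_{J}$. On $\cI_{1}$ the system $\widetilde{\Psi}$ has increments $\widetilde{\sa}_{J}\psi_{Q}$, so the induction hypothesis applies to it. Thus $\Vert\Pi^{\Psi}f\Vert_{\cI_{1}}\leq C_{B,N,\eta}\Vert f\Vert$. Since $\Vert v\Vert_{\cI\setminus\cI_{1}}\leq\eta\Vert v\Vert$, we conclude that
\[
\mathfrak{P}\leq\eta\Vert\Pi^{\Psi}\Vert+C_{B,N,\eta}.
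\]
The norm of $\Pi^{\Psi}$ is finite because $\cJ$ is finite. Choose $\eta$ small and use Step 1.
\end{proof}

\subsection{The argument for the Riesz kernel}

The next proposition is the only place in the proof of Theorem \ref{thm:model} where we use more than the size and smoothness of $K$.

\begin{proposition}\label{leaf}
Let $R$ be a node, and let $v\geq0$ be bounded and vanish on $R$. Then for all $f$,
\[
\sum_{J\in\cJ(R)}\min\{|\Pi_{R}f(J)|^{2},\ \fm_{J}(\rP_{J}v)^{2}\}\lesssim\Vert\mathbf{1}_{R}f\Vert^{2}+\sum_{\widehat{S}=R}\rV_{S}(Tv).
\]
\end{proposition}

\begin{proof}
We have $\Pi_{R}f=\Phi_{R}\cdot f_{R}+\sum_{\widehat{S}=R}\Pi_{S}(f-f_{R})$. Fix a successor $S$ of $R$, and put $H\equiv Tv$ and $\Lambda\equiv\int\Gamma(x_{S}-y)v(y)\,d\sigma(y)$. By (\ref{test}) and (\ref{harnack}), it suffices to prove for all $f$ that
\begin{equation}\label{goal}
\Vert g\Vert^{2}\lesssim\Vert\mathbf{1}_{S}f\Vert^{2}+\rV_{S}(H),\qquad g_{J}\equiv\min\{|\Pi_{S}f(J)|,\Lambda\fm_{J}^{1/2}\}.
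\end{equation}
We may assume $\Lambda>0$ and $\omega(S)>0$.

\emph{Step 1: a surface of bounded dimension.} Since
\[
\nabla K(z)=\Gamma(z)\Big(\mathrm{Id}-(s+1)\frac{z\otimes z}{|z|^{2}+\varepsilon^{2}}\Big),
\]
we have $\nabla H(x_{S})=\Lambda(\mathrm{Id}-(s+1)A)$ with $A\geq0$ and $\operatorname{tr}A\leq1$. Let $V$ be the span of the eigenvectors of $A$ with eigenvalue greater than $1/D$. Then $\dim V<D$, and the restriction $A'$ of $\nabla H(x_{S})$ to $V^{\perp}$ satisfies $A'\geq\Lambda/2$. With $P_{V}$ and $P_{V^{\perp}}$ the orthogonal projections, define
\[
\Theta(x)\equiv P_{V}(x-x_{S})+(A')^{-1}P_{V^{\perp}}\big(H(x)-H(x_{S})\big).
\]
Then $\nabla\Theta(x_{S})=\mathrm{Id}$, and $|\nabla^{m}\Theta|\lesssim_{m}(C_{0}\ell(S))^{1-m}$ on $B(x_{S},C_{0}\ell(S)/2)$ for $m\geq2$. For large $C_{0}$ we get $|\nabla\Theta-\mathrm{Id}|\leq\frac12$ on $B(x_{S},20\ell(S))$. So $\Theta$ has a smooth $2$-Lipschitz inverse on $B(0,10\ell(S))$. Let $\zeta$ be the $\omega$-average of $P_{V^{\perp}}\Theta$ over $S$, and define
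\[
\pi(x)\equiv\Theta^{-1}\big(P_{V}(x-x_{S})+\zeta\big),\qquad x\in B(x_{S},4\ell(S)).
\]
This map depends only on $P_{V}x$, is $2$-Lipschitz, and satisfies $|\nabla^{m}\pi|\lesssim_{m}\ell(S)^{1-m}$ for $m\geq1$. For $x\in S$ we have $w(x)\equiv|x-\pi(x)|\leq2|P_{V^{\perp}}\Theta(x)-\zeta|$. Therefore, with the norm taken in $L^{2}(S,\omega)$,
\begin{equation}\label{flat}
\Lambda^{2}\Vert w\Vert^{2}\leq16\rV_{S}(H).
\end{equation}

Put $e_{J}\equiv\Vert\mathbf{1}_{J}w\Vert$. Passing to maximal cells $J$, we see that for $\delta>0$,
\begin{equation}\label{count}
\sum\{\fm_{J}:J\in\cJ(S),\ e_{J}^{2}>\delta\fm_{J}\}\leq2\delta^{-1}\Vert w\Vert^{2}.
\end{equation}
Let $\cJ_{\ast}\equiv\{J\in\cJ(S):e_{J}^{2}\leq\fm_{J},\ \omega(J)>0\}$. By (\ref{flat}) and (\ref{count}), in proving (\ref{goal}) we may restrict $g$ to $\cJ_{\ast}$, and we may assume $\Vert g\Vert\geq\Lambda\Vert w\Vert$. Each $J\in\cJ_{\ast}$ contains a point where $w\leq\ell(J)$, so
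\begin{equation}\label{near}
\pi(B(x_{J},t))\subset B(x_{J},6t)\qquad\text{for }\ell(J)\leq t\leq2\ell(S).
\end{equation}

\emph{Step 2: approximation by polynomials.} For $Q\subsetneq S$ let $\phi_{Q}\equiv T\mathbf{1}_{\widehat{Q}\setminus Q}$ and $\psi_{Q}\equiv\phi_{Q}\circ\pi$. Let $\cP$ consist of the polynomials in $P_{V}x$ of degree at most $\kappa$, so that $N\lesssim1$. We check (\ref{F1}) and (\ref{F2}) with top node $S$. The first follows from (\ref{near}).

For the second, let $Q=Q^{0}\subsetneq Q^{1}\subsetneq\cdots$ be all the \emph{cells} between $Q$ and $S$. Then $\psi_{Q}^{\ast}=\sum_{i}\psi^{i}$ with $\psi^{i}\equiv(T\mathbf{1}_{Q^{i+1}\setminus Q^{i}})\circ\pi$. Let $I\in\mathfrak{C}^{m}(Q)$ and write $\ell(Q^{i})=2^{j}\ell(I)$, so that $j\geq i+m$. We claim that for some $p\in\cP\otimes X$,
\begin{equation}\label{taylor}
|\psi^{i}-p|_{J}\lesssim2^{-Dj}\,2^{k(J,Q^{i})/2}\,\frac{\sigma(Q^{i+1})}{\ell(Q^{i})^{s+1}}\qquad\text{for all }J\in\cJ_{\ast}(I).
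\end{equation}
Put $d\equiv2^{j/2}\ell(I)$. Suppose first that $\rho_{Q^{i}}(x_{J_{0}})\geq24d$ for some $J_{0}\in\cJ_{\ast}(I)$. The ball $B(x_{J_{0}},2\ell(I))$ contains all the $B_{J}$, and on it $|\nabla^{\kappa+1}\psi^{i}|\lesssim\sigma(Q^{i+1})d^{-s-1-\kappa}$ by (\ref{near}). The Taylor polynomial at $x_{J_{0}}$ then satisfies (\ref{taylor}), because $\kappa-s-1\geq2D$. If there is no such $J_{0}$, then (\ref{good}) gives $2^{-k(J,Q^{i})/4}\lesssim2^{-j/(8\gamma)}=2^{-Dj}$ for every $J\in\cJ_{\ast}(I)$. In this case $p=0$ works, by (\ref{poisson}) and (\ref{near}).

By (\ref{taylor}) and (\ref{basic}), the left side of (\ref{F2}) with $\psi^{i}$ in place of $\psi_{Q}^{\ast}$ is $\lesssim4^{-D(i+m)}\sigma(Q^{i+1})$. Since $Q$ is regular, this is $\lesssim2^{-Di}4^{-m}\sigma(Q)$. Minkowski's inequality in $i$ gives (\ref{F2}).

\emph{Step 3: moving onto the surface.} The increments of $\Phi$ are $\Delta_{J}'\phi_{Q}$. By (\ref{near}), the errors $E_{J,Q}\equiv\Delta_{J}'(\phi_{Q}-\psi_{Q})$ satisfy $|E_{J,Q}|\lesssim e_{J}\rP_{J}\mathbf{1}_{\widehat{Q}\setminus Q}$ for $J\in\cJ_{\ast}(Q)$.

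For $m\geq0$, consider the class of $J$ with $4^{-m-1}\fm_{J}<e_{J}^{2}\leq4^{-m}\fm_{J}$. On this class put $\nu_{J}\equiv\Lambda g_{J}e_{J}\leq2^{-m}\Lambda^{2}\fm_{J}$. By (\ref{count}) we have $\sum e_{J}^{2}\lesssim\Vert w\Vert^{2}$ over the class, and so $\sum\nu_{J}\lesssim\Lambda\Vert w\Vert\Vert g\Vert\leq\Vert g\Vert^{2}$. Lemma \ref{weak}(a) with $\tau_{J}=2^{-m/2}\Lambda$ bounds the sum of $g_{J}e_{J}\rP_{J}u$ over the class by $C2^{-m/2}\Vert u\Vert\Vert g\Vert$.

Summing in $m$, we can apply Lemma \ref{discard} with $B\lesssim1$ and $\eta=\frac12$. On the resulting set $\cI_{1}$, the system $\widetilde{\Phi}$ satisfies the hypotheses of Proposition \ref{rank} with $\sa_{J}=\Delta_{J}'$. Hence $\Vert g\Vert\leq2\Vert g\Vert_{\cI_{1}}\leq2\Vert\Pi_{S}f\Vert_{\cI_{1}}\lesssim\Vert\mathbf{1}_{S}f\Vert$.
\end{proof}

\subsection{Two corona decompositions}

Let $\cF$ be a family of nodes with largest element $R$. The \emph{corona} of $F\in\cF$ consists of the nodes $S$ for which $F$ is the smallest member of $\cF$ containing $S$. Let $\sD_{F}$ be the sum of the projections $D_{S}$ over this corona. We say that $\cF$ is \emph{adapted} to $f$ if the $\cF$-children of each $F$ have total $\sigma$-measure at most $\frac12\sigma(F)$, and $|f_{S}|\leq4\alpha_{F}$ on the corona of $F$, where $\alpha_{F}\equiv|f|_{F}$. In that case Carleson embedding and duality give
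\begin{equation}\label{sparse}
\sum_{F}\alpha_{F}^{2}\sigma(F)\leq\Big\Vert\sum_{F}\alpha_{F}\mathbf{1}_{F}\Big\Vert^{2}\lesssim\Vert f\Vert^{2}.
\end{equation}
The usual principal nodes, obtained by stopping when $|f|_{S}>4\alpha_{F}$, form an adapted family.

\begin{lemma}\label{corona1}
If $\cF$ is adapted to $f$, then $\Vert\Pi_{R}f\Vert^{2}\lesssim\Vert f\Vert^{2}+\sum_{F\in\cF}\Vert\Pi_{F}\sD_{F}f\Vert^{2}$.
\end{lemma}

\begin{proof}
For $J\in\cJ(R)$, let $R=F_{0}\supsetneq\dots\supsetneq F_{M}$ be the members of $\cF$ containing $I_{J}$. Then $\Pi_{R}f(J)=\sum_{m=0}^{M}h_{m}$, where
\[
h_{m}\equiv(\Pi_{F_{m}}f-\Pi_{F_{m+1}}f)(J)=\big(\Phi_{F_{m}}\cdot f_{F_{m}}+\Pi_{F_{m}}\sD_{F_{m}}f-\Phi_{F_{m+1}}\cdot f_{F_{m+1}}\big)(J),
\]
and terms involving $F_{M+1}$ are zero. By (\ref{test}) and (\ref{sparse}), $\sum_{J}\sum_{m}|h_{m}|^{2}$ obeys the desired bound. So for each $J$ we may neglect a bounded number of the $h_{m}$. In particular we may assume $M\geq2$.

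Put $t(F_{0})=t(F_{1})=0$ and
\[
t(F_{m+2})\equiv\alpha_{F_{m}}\int_{F_{m}\setminus F_{m+1}}\Gamma(x_{F_{m+2}}-y)\,d\sigma(y),\qquad\Lambda(F_{m})\equiv\sum_{i\leq m}t(F_{i}).
\]
These numbers depend only on the indicated node. By (\ref{harnack}), $t(F_{m+2})$ is within a factor $2$ of $\alpha_{F_{m}}\rP_{J}\mathbf{1}_{F_{m}\setminus F_{m+1}}$. For $m\leq M-2$, summation by parts gives
\[
|h_{m}|=\Big|\sum_{F_{m+1}\subseteq Q\subsetneq F_{m}}\Delta_{J}'T\mathbf{1}_{\widehat{Q}\setminus Q}\cdot f_{\widehat{Q}}\Big|\lesssim t(F_{m+2})\,\fm_{J}^{1/2}.
\]
Call $F_{m}$, $m\geq2$, a \emph{jump} if $t(F_{m})\geq\frac12\Lambda(F_{m})$. Note that $F_{2}$ is a jump. Let $S=F_{j+2}$ be the last jump containing $I_{J}$. We distinguish two cases for $J$.

\emph{Case 1: $\Lambda(F_{M})>32t(S)$.} Let $2^{i}\leq\Lambda(F_{M})<2^{i+1}$, so that $\sum_{m\leq M-2}|h_{m}|\lesssim2^{i}\fm_{J}^{1/2}$. We have $\Lambda(S)<2^{i-3}$, and below $S$ each step less than doubles $\Lambda$. So the first $m_{0}$ with $\Lambda(F_{m_{0}})\geq2^{i-3}$ satisfies $\Lambda(F_{m_{0}+1})<2^{i-1}$. Thus $\sum_{m\geq m_{0}}t(F_{m+2})\geq2^{i-1}$, and
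\[
\rP_{J}u_{i}\geq2^{i-2},\qquad\text{where }u_{i}\equiv\sum\{\alpha_{F}\mathbf{1}_{F}:2^{i-3}\leq\Lambda(F)<2^{i+1}\}.
\]
By Lemma \ref{weak}(b) and (\ref{sparse}), these $J$ contribute $\lesssim\sum_{i}\Vert u_{i}\Vert^{2}\leq\Vert\sum_{i}u_{i}\Vert^{2}\lesssim\Vert f\Vert^{2}$.

\emph{Case 2: $\Lambda(F_{M})\leq32t(S)$.} Write $\Pi_{R}f(J)=\sum_{m<j}h_{m}+h_{j}+h_{j+1}+\Pi_{S}f(J)$. The function $v\equiv\sum_{m<j}\alpha_{F_{m}}\mathbf{1}_{F_{m}\setminus F_{m+1}}$ depends only on $F_{j}$, and $\sum_{m<j}|h_{m}|\lesssim\fm_{J}^{1/2}\rP_{J}v$. Since $S$ is a jump,
\[
\rP_{J}v\leq2\Lambda(F_{j+1})\leq2t(S)\leq4\alpha_{F_{j}}\rP_{J}\mathbf{1}_{F_{j}}.
\]
By Lemma \ref{weak}(c), the sums over $m<j$ contribute $\lesssim\sum_{F}\alpha_{F}^{2}\sigma(F)$.

Next, let $f^{S}$ be $f_{S}\mathbf{1}_{S}$ plus the sum of $\sD_{F}f$ over those $F$ for which $S$ is the last jump containing $F$. Then $\Pi_{S}f(J)=\Pi_{S}f^{S}(J)$ and $\sum_{S}\Vert f^{S}\Vert^{2}\lesssim\Vert f\Vert^{2}$. With $v^{S}\equiv C\alpha_{F_{j}}\mathbf{1}_{F_{j}\setminus F_{j+1}}$, the hypothesis of this case gives
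\[
|\Pi_{S}f(J)|\leq|h_{M-1}|+|h_{M}|+\min\{|\Pi_{S}f^{S}(J)|,\ \fm_{J}^{1/2}\rP_{J}v^{S}\}.
\]
Apply Proposition \ref{leaf} on each jump $S$. This finishes the proof, since $\sum_{S}\rV_{S}(Tv^{S})\lesssim\sum_{F}\alpha_{F}^{2}\sigma(F)$ by (\ref{osc}).
\end{proof}

The second decomposition does not depend on $f$, and its stopping nodes need not satisfy a Carleson condition. Fix a node $F$. Put $\lambda(F)\equiv0$ and
\[
\lambda(Q)\equiv\int_{F\setminus\widehat{Q}}\Gamma(x_{Q}-y)\,d\sigma(y),\qquad Q\subsetneq F.
\]
By (\ref{harnack}), $\lambda(Q)$ is within a factor $2$ of $\rP_{J}\mathbf{1}_{F\setminus\widehat{Q}}$ for $J\in\cJ(Q)$. Let $\cG(F)$ be the family with largest element $F$ in which the children of $G$ are the maximal nodes $Q\subsetneq G$ with $\lambda(Q)>8\lambda(G)$.

\begin{lemma}\label{corona2}
For all $f$ we have $\Vert\Pi_{F}f\Vert^{2}\lesssim\Vert f\Vert^{2}+\sum_{G\in\cG(F)}\Vert\Pi_{G}\sD_{G}f\Vert^{2}$.
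\end{lemma}

\begin{proof}
For $J\in\cJ(F)$, let $F=G_{0}\supsetneq\dots\supsetneq G_{M}$ be the members of $\cG(F)$ containing $I_{J}$. The last three coronas contribute to the sum on the right, so we may assume $M\geq3$. The rest of $\Pi_{F}f(J)$ equals
\begin{equation}\label{rest}
\Phi_{F}(J)\cdot f_{G_{M-2}}-\sum_{m\leq M-3}\Delta_{J}'T\Big(\sum_{G_{m+1}\subseteq Q\subsetneq G_{m}}\mathbf{1}_{F\setminus Q}\,\delta_{Q}f\Big).
\end{equation}
Fix $m\leq M-3$, and write $l\equiv M-m-2\geq1$ and $G'\equiv G_{m+1}$. Then
\[
\rP_{J}\mathbf{1}_{F\setminus G'}\leq2\lambda(G_{m+2})\leq2\cdot8^{-l}\lambda(G_{M})\leq4\cdot8^{-l}\rP_{J}\mathbf{1}_{F},
\]
and hence
\begin{equation}\label{inner}
\rP_{J}\mathbf{1}_{F\setminus G'}\leq8^{1-l}\rP_{J}\mathbf{1}_{G'}.
\end{equation}
The inner sum in (\ref{rest}) vanishes on $G'$. By telescoping, it is bounded by $2\inf_{G'}\mathcal{M}(\sD_{G_{m}}f)$. By (\ref{inner}) and Lemma \ref{weak}(c), the terms with a given $l$ have squared norm
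\[
\lesssim8^{-2l}\sum_{G}\ \sum_{G'\text{ child of }G}\sigma(G')\inf_{G'}\mathcal{M}(\sD_{G}f)^{2}\lesssim8^{-2l}\Vert f\Vert^{2}.
\]

For the first term of (\ref{rest}), suppose that $G_{M-2}\subseteq Q\subseteq F$. Then (\ref{inner}) gives $\rP_{J}\mathbf{1}_{F\setminus Q}\leq\rP_{J}\mathbf{1}_{Q}$. Also $\Phi_{F}(J)=\Phi_{Q}(J)+\Delta_{J}'T\mathbf{1}_{F\setminus Q}$. By (\ref{test}) and Lemma \ref{weak}(c), the sum of $|\Phi_{F}(J)|^{2}$ over all such $J$ is $\lesssim\sigma(Q)$. The Carleson embedding theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
By Lemma \ref{zone} it suffices to bound $\Pi_{Q_{0}}f$. Starting from $Q_{0}$, let the $\cF$-children of $F$ be the maximal nodes $Q\subsetneq F$ with $|f|_{Q}>4|f|_{F}$ or $\rV_{Q}(T\mathbf{1}_{F})>C\sigma(Q)$. For large $C$, (\ref{osc}) shows that $\cF$ is adapted to $f$. It also shows that
\begin{equation}\label{energy}
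\sum_{\widehat{S}=R}\rV_{S}(T\mathbf{1}_{F\setminus R})\lesssim\sigma(R)\qquad\text{for all }R\text{ in the corona of }F.
\end{equation}
By Lemmas \ref{corona1} and \ref{corona2}, it suffices to prove $\Vert\Pi_{G}f'\Vert\lesssim\Vert f'\Vert$ for $f'=\sD_{G}\sD_{F}f$, where $F\in\cF$ and $G\in\cG(F)$. Apply Lemma \ref{corona1} once more, now to the principal nodes $R$ of $f'$ in $G$. Put $h\equiv\sD_{R}f'$ and $\alpha\equiv|f'|_{R}$. By (\ref{sparse}), it remains to prove
\begin{equation}\label{last}
\Vert\Pi_{R}h\Vert^{2}\lesssim\Vert h\Vert^{2}+\alpha^{2}\sigma(R).
\end{equation}

Let $\mathcal{B}$ be the intersection of the coronas of $F$, $G$ and $R$. If $h\neq0$, then $R\in\mathcal{B}$. We have $|h_{S}|\leq5\alpha$ for $S\in\mathcal{B}$, and $\delta_{Q}h=0$ unless $\widehat{Q}\in\mathcal{B}$. For $J\in\cJ(R)$, let $S$ be the smallest node of $\mathcal{B}$ containing $I_{J}$. From $\Pi_{R}h(J)=\sum_{Q}\Phi_{Q}(J)\cdot\delta_{Q}h$, remove the at most two terms with $Q=S$ or $\widehat{Q}=S$. By (\ref{test}), these contribute $\lesssim\Vert h\Vert^{2}$ to (\ref{last}). If anything remains, it equals
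\[
\Phi_{R}(J)\cdot h_{\widehat{S}}-\Delta_{J}'T\Big(\sum_{\widehat{S}\subseteq Q\subsetneq R}\mathbf{1}_{R\setminus Q}\,\delta_{Q}h\Big).
\]
The first term contributes $\lesssim\alpha^{2}\sigma(R)$. The second has size $\lesssim\alpha\fm_{J}^{1/2}\rP_{J}\mathbf{1}_{F\setminus\widehat{S}}$. Since $S$ lies in the corona of $G$ and $R\subseteq G$,
\[
\rP_{J}\mathbf{1}_{F\setminus\widehat{S}}\leq2\lambda(S)\leq16\lambda(G)\leq32\rP_{J}\mathbf{1}_{F\setminus R}.
\]
So, up to terms already controlled, $|\Pi_{R}h(J)|$ is at most $\min\{|\Pi_{R}h(J)|,\fm_{J}^{1/2}\rP_{J}v\}$ with $v=C\alpha\mathbf{1}_{F\setminus R}$. Proposition \ref{leaf} and (\ref{energy}) give (\ref{last}). This proves Theorem \ref{thm:model}, and with it Theorem \ref{main}.
\end{proof}

\section{General smooth kernels}\label{sec:counter}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $M=n-1$, and let $\mathbf{e}_{0},\dots,\mathbf{e}_{M}$ be the standard basis of $\mathbb{R}^{n}$. For $m=M,M-1,\dots,1$ in turn, we choose a large integer $N_{m}\geq2$ and put
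\[
\delta_{m}\equiv(4N_{m})^{-\frac{1}{2s}},\qquad q_{m}\equiv\frac{\delta_{m}}{100}\prod_{i>m}\delta_{i}q_{i}^{N_{i}}.
\]
Consider words $v=(k_{1},\dots,k_{m})$ of length $|v|=m\leq M$, with $1\leq k_{i}\leq N_{i}$. Let $v|i$ be the prefix of length $i$, and let $\widehat{v}\equiv v|(m-1)$. Put
\[
r_{v}\equiv\prod_{i\leq m}q_{i}^{k_{i}}\prod_{i<m}\delta_{i},\qquad z_{v}\equiv\sum_{i=1}^{m}r_{v|i}\,\mathbf{e}_{0},\qquad\sigma_{m}\equiv\prod_{i\leq m}\delta_{i}^{2s}=\frac{4^{-m}}{N_{1}\cdots N_{m}}.
\]
In lexicographic order, the $r_{v}$ decrease by a factor of at least $100$ at each step.

Let $\sigma$ have mass $\sigma_{|v|}$ at $z_{v}$ for each word with $0\leq|v|<M$. For each word $w=(k_{1},\dots,k_{M})$, let $\omega$ have mass $\omega_{w}\equiv r_{w}^{2s}/\sigma_{M-1}=\prod_{i}q_{i}^{2sk_{i}}$ at the point
\[
x_{w}\equiv z_{w}+\sum_{m=1}^{M}h_{m}(w)\,\mathbf{e}_{m},\qquad h_{m}(w)\equiv\frac{r_{w|m}^{s+1}}{(N_{m}\cdots N_{M}\,\sigma_{m-1}\,\omega_{w})^{1/2}}.
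\]
Since $\sigma_{m-1}\omega_{w}=r_{w|m}^{2s}\prod_{i>m}q_{i}^{2sk_{i}}$, we have
\[
\frac{h_{m}(w)}{r_{w}}\leq C'N_{m}^{-1/2}\delta_{m}^{-1}=2C'\delta_{m}^{s-1},
\]
where $C'$ depends only on the parameters of index greater than $m$. Because $s>1$, we can choose $N_{m}$ so large that $h_{m}(w)\leq r_{w}/(100M)$ for all $w$.

Let $E_{v}$ be the set of atoms whose words begin with $v$, so that $\sigma(E_{v})\leq\frac43\sigma_{|v|}$. Suppose a ball $B$ meets both supports. Let $v$ be the longest common prefix of its atoms, and let $u$ be the first child of $v$ such that $E_{u}$ meets $B$. Then $r_{B}\gtrsim r_{u}$, $\sigma(B)\leq\frac43\sigma_{|v|}$ and $\omega(B)\leq2r_{u}^{2s}/\sigma_{|v|}$. Thus $A_{2}^{s}(\sigma,\omega)\lesssim1$.

Define the kernel
\[
U(x,y)\equiv\sum_{|v|\geq1}\frac{\langle x,\mathbf{e}_{|v|}\rangle}{r_{v}^{s+1}}\,\chi\Big(\frac{10|x-z_{v}|}{r_{v}}\Big)\chi\Big(\frac{10|y-z_{\widehat{v}}|}{r_{v}}\Big).
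\]
On the support of the $v$th term, $\frac35r_{v}\leq|x-y|\leq\frac75r_{v}$ and $|\langle x,\mathbf{e}_{|v|}\rangle|\leq r_{v}$. So the supports are disjoint, and the kernel estimates hold uniformly in $n$. On the atoms, the first cutoff equals $\mathbf{1}_{E_{v}}$. The second equals $1$ at $z_{\widehat{v}}$ and vanishes at atoms outside $E_{\widehat{v}}$. Hence, with $\mathbf{N}\equiv N_{1}\cdots N_{M}$, for $f\geq0$ we have
\begin{equation}\label{sandwich}
\sum_{m=0}^{M-1}2^{-m}f(z_{w|m})\leq(\mathbf{N}\omega_{w})^{1/2}\,U(f\sigma)(x_{w})\leq\frac43\sum_{m=0}^{M-1}\frac{2^{-m}}{\sigma(E_{w|m})}\int_{E_{w|m}}f\,d\sigma.
\end{equation}
For $f(z_{v})=2^{|v|}$ we get $\Vert f\Vert^{2}=M$ and $\Vert U(f\sigma)\Vert\geq M$. So the norm is at least $\sqrt{M}$.

Now let $f=\mathbf{1}_{E}$, and consider the terms on the right of (\ref{sandwich}) in which the average of $f$ lies in $(2^{-i-1},2^{-i}]$. Their sum is $\lesssim2^{-i}2^{-|v|}$, where $v$ is the shortest such prefix of $w$. These sets $E_{v}$ are disjoint, so the squared $L^{2}(\omega)$ norm of this part is $\lesssim4^{-i}\sum_{v}\sigma(E_{v})\lesssim2^{-i}\sigma(E)$. Summing the norms over $i\geq0$ gives the first testing inequality.

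Finally, the masses $\omega_{w}$ are lacunary, so $\sum_{x_{w}\in E\cap E_{v}}\omega_{w}^{1/2}\lesssim\omega(E\cap E_{v})^{1/2}$. Dualizing the upper bound in (\ref{sandwich}) gives
\[
0\leq U^{\ast}(\mathbf{1}_{E}\omega)\lesssim\sum_{m=0}^{M-1}\frac{2^{-m}}{\mathbf{N}^{1/2}\sigma_{m}}\sum_{|v|=m}\omega(E\cap E_{v})^{1/2}\,\mathbf{1}_{E_{v}}\qquad\sigma\text{-a.e.}
\]
The $m$th term has squared $L^{2}(\sigma)$ norm $\lesssim\omega(E)/(N_{m+1}\cdots N_{M})$. Summing the norms over $m$ gives the second testing inequality.
\end{proof}

\section{Concluding remarks}

The choice of regularization is immaterial. When $A_{2}^{s}(\sigma,\omega)$ is finite, (\ref{schur}) shows that $T_{\sigma}$ differs from the sharply truncated Riesz transform by an operator of norm $\lesssim A_{2}^{s}(\sigma,\omega)$. The proof of Lemma \ref{A2} also applies to sharp truncations, on letting the truncation radius tend to zero. So Theorem \ref{main} holds for these as well.

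Our constant depends on $s$. For the classical Riesz transform, where $s=n$, it therefore still depends on the dimension, and we have not tried to determine its growth. We have also not treated common point masses.

It would be interesting to know which homogeneous kernels share the dimension-free property of the Riesz kernel. We also do not know whether the Haar testing theorem of \cite{AlLuSa} has a dimension-free form, with balls replaced by the weighted Haar wavelets of a single grid as in Section \ref{sec:model}.

\begin{thebibliography}{LiShVoWi}

\bibitem[AlLuSa]{AlLuSa} M. Alexis, J. L. Luna-Garcia and E. T. Sawyer, \emph{Haar basis testing}, arXiv:2309.03743.

\bibitem[CKR]{CKR} G. Calinescu, H. Karloff and Y. Rabani, \emph{Approximation algorithms for the 0-extension problem}, SIAM J. Comput. \textbf{34} (2004/05).

\bibitem[CuTr]{CuTr} A. Culiuc and S. Treil, \emph{The Carleson embedding theorem with matrix weights}, Int. Math. Res. Not. (2019).

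\bibitem[Hyt]{Hyt} T. Hyt\"onen, \emph{The two-weight inequality for the Hilbert transform with general measures}, arXiv:1312.0843.

\bibitem[HyMa]{HyMa} T. Hyt\"onen and H. Martikainen, \emph{Non-homogeneous $Tb$ theorem and random dyadic cubes on metric measure spaces}, arXiv:0911.4387.

\bibitem[Lac]{Lac} M. T. Lacey, \emph{Two weight inequality for the Hilbert transform: a real variable characterization, II}, Duke Math. J. \textbf{163} (2014).

\bibitem[LaSaShUr]{LaSaShUr} M. T. Lacey, E. T. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{Two weight inequality for the Hilbert transform: a real variable characterization, I}, Duke Math. J. \textbf{163} (2014).

\bibitem[LaWi]{LaWi} M. T. Lacey and B. D. Wick, \emph{Two weight inequalities for Riesz transforms: uniformly full dimension weights}, arXiv:1312.6163.

\bibitem[LiSaShWi]{LiSaShWi} J. Li, E. T. Sawyer, C.-Y. Shen and B. D. Wick, \emph{Quadratic testing for the Hilbert transform and the Riesz transforms}, arXiv:2612.37913.

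\bibitem[LiShVoWi]{LiShVoWi} J. Li, C.-Y. Shen, A. Volberg and B. D. Wick, \emph{Two-weight $T1$ theorem for the Riesz transform}, arXiv:2612.32079.

\bibitem[MeNa]{MeNa} M. Mendel and A. Naor, \emph{Ramsey partitions and proximity data structures}, J. Eur. Math. Soc. \textbf{9} (2007).

\bibitem[NaTa]{NaTa} A. Naor and T. Tao, \emph{Random martingales and localization of maximal inequalities}, J. Funct. Anal. \textbf{259} (2010).

\bibitem[NTV]{NTV} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. \textbf{190} (2003).

\bibitem[RaSaWi]{RaSaWi} R. Rahm, E. T. Sawyer and B. D. Wick, \emph{Weighted Alpert wavelets}, J. Fourier Anal. Appl. \textbf{27} (2021).

\bibitem[Tol]{Tol} X. Tolsa, \emph{Littlewood--Paley theory and the $T(1)$ theorem with non-doubling measures}, Adv. Math. \textbf{164} (2001).

\end{thebibliography}

\end{document}
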